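\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\CM}{\lambda_{\mathrm{CM}}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\e}{\varepsilon}

\title[Adiabatic limits of stability thresholds]{Adiabatic limits of stability thresholds and cscK metrics on singular fibrations}
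\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the limit of the delta invariant as the polarization of a flat fibration degenerates to a class on the base. When the fibres are Calabi--Yau, or are K-stable Fano varieties, we also show that the K-stability threshold converges to a twisted threshold of the base. The sign of the latter, if nonzero, decides whether the adiabatic classes contain cscK metrics. This extends Fine's existence theorem to Fano fibrations with singular fibres, and Hattori's theorem on Calabi--Yau fibrations to bases of any dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Fibrations are among the main sources of constant scalar curvature K\"ahler (cscK) metrics. In this paper a \emph{fibration} is a flat surjective morphism $f:X\to B$, with connected fibres, between complex projective manifolds. Its fibres $X_y$ may be singular. Put $n=\dim X$, $b=\dim B\geq1$ and $m=n-b\geq1$. Fix ample $\QQ$-line bundles $L$ on $B$ and $H$ on $X$, and consider the \emph{adiabatic classes}
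$$
\xi_\e:=f^*L+\e H,\qquad \e\in(0,1]\cap\QQ.
$$

Suppose first that $f$ is a submersion whose fibres are cscK and have no holomorphic vector fields. Fine \cite{F04,F07} and Dervan--Sektnan \cite{DS} showed that, for small $\e$, a nondegenerate solution of a twisted cscK equation on $B$ gives rise to a cscK metric in $\xi_\e$. The twist represents the CM class. In the other direction, Dervan--Ross \cite{DR} showed that K-semistability of the adiabatic classes forces twisted K-semistability of the base. However, most fibrations have singular fibres, and there the perturbation method breaks down. The problem is whether stability of the base still implies existence on $X$.

This is known in some cases. Jian--Shi--Song \cite{JSS} treated the Iitaka fibration when $K_X$ is semiample. Sj\"ostr\"om Dyrefelt \cite{SD} recently treated Lefschetz pencils with canonically polarized fibres. The result closest to ours is due to Hattori.

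\begin{theorem}[\cite{H}]
\label{thm:hattori}
Assume that $B$ is a curve.
\begin{enumerate}
\item As $\e\to0$, $\delta(\xi_\e)$ converges to $\delta_0:=2\min_{y}\lct(X,X_y)/\deg L$.
\item If $K_X\equiv f^*D$ and $\delta_0+\deg D/\deg L>0$, then $\xi_\e$ contains a cscK metric for all small $\e$.
\end{enumerate}
\end{theorem}

These results come from bounding the entropy part and the energy part of the K-energy separately, as in \cite[\S6.2]{Z}. For Fano fibres this cannot work, because $\delta(\xi_\e)$ stays bounded while the energy part can be negative of order $1/\e$. To our knowledge the problem has remained open both for K-stable Fano fibres and for Calabi--Yau fibres over a base of dimension at least two.

\subsection{Main results}
We solve the problem in these two cases. Assume that one of the following holds for some $\QQ$-divisor $D$ on $B$.
\begin{itemize}
\item[(CY)] $K_X\equiv f^*D$. No condition is imposed on the singular fibres. In this case put $\chi:=D$.
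\item[(F)] $K_X\equiv-H+f^*D$, and every fibre is a K-stable Fano variety with klt singularities. In this case put $\chi:=K_B+\CM$, where
$$
\CM:=-\frac{f_*\big((-K_{X/B})^{m+1}\big)}{(m+1)(-K_{X_y})^m}.
$$
\end{itemize}
For a divisorial valuation $w$ on $B$, let
$$
A_f(w):=\inf\big\{A_X(v)\ \big|\ v\text{ divisorial on }X,\ v|_{\CC(B)}=w\big\},
$$
where $A_X$ is the log discrepancy. In case (CY) this is the log discrepancy of $B$ with respect to the discriminant of $f$. In case (F) it equals $A_B(w)$. The \emph{twisted stability threshold} of the base is
\begin{equation}
\label{eq:sigma-f}
\sigma_f(L):=\inf_\nu\frac{\int A_f\,d\nu+\nabla_\chi\|\nu\|_L}{\|\nu\|_L}.
\end{equation}
Here $\nu$ runs over the nontrivial divisorial measures on $B$, $\|\nu\|_L$ is the energy of $\nu$, and $\nabla_\chi$ is the derivative as $L$ moves in the direction $\chi$ (see Section \ref{sec:pre}). This is the twisted version of the threshold $\sigma(\cdot)$ of Boucksom--Jonsson \cite{BJ23}, whose sign governs the existence of cscK metrics.

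\begin{theorem}
\label{thm:main}
Let $f$ be a fibration of type (CY) or (F).
\begin{enumerate}
\item If $\sigma_f(L)>0$, then $\xi_\e$ contains a cscK metric for all small $\e$.
\item If $\sigma_f(L)<0$, then $\xi_\e$ contains no cscK metric for any small $\e$.
\end{enumerate}
\end{theorem}

Over a curve the threshold can be computed, and we get the following.

\begin{corollary}
\label{cor:curve}
Let $f$ be a fibration of type (F) over a curve. If $B\not\cong\PP^1$, or if $f$ is not isotrivial, then $\xi_\e$ contains a cscK metric for all small $\e$.
\end{corollary}

For instance, this applies to Lefschetz pencils of cubic surfaces, threefolds and fourfolds. Examples over higher dimensional bases are given in Section \ref{sec:exist}.

Our method comes from Zhang's proof that $\delta$ is continuous on the big cone \cite{Z}, which builds on Dervan's argument for the $\alpha$-invariant. We take two ideas from that paper. The first is to obtain continuity of a threshold from a comparison principle for the energies of two nearby classes, with rescaling used to pay for the error. The second is to regard $\delta$ as the best constant with which entropy dominates energy.

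The comparison in \cite{Z} requires one class to be pinched between two multiples of the other. This fails for us, as $f^*L$ is not big. We prove instead a comparison principle whose error is $\e$ times the \emph{entropy} (Proposition \ref{prop:comparison}). By the second idea such an error is harmless. So continuity extends to this part of the boundary of the big cone.

\begin{theorem}
\label{thm:delta}
For any fibration $f$, put $\delta_f(L):=\inf_wA_f(w)/S_L(w)$, where $w$ runs over the nontrivial divisorial valuations on $B$. Then
$$
\delta(\xi_\e)=\delta_f(L)+O(\e).
$$
\end{theorem}

This extends Theorem \ref{thm:hattori}.(1) to all bases and adds a rate of convergence. Theorem \ref{thm:main} follows from the analogous statement for $\sigma$.

\begin{theorem}
\label{thm:sigma}
There is $\alpha>0$, depending only on $n$, such that every fibration of type (CY) or (F) satisfies
$$
\sigma(\xi_\e)=\sigma_f(L)+O(\e^\alpha).
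$$
\end{theorem}

In case (F) the comparison principle alone is too coarse, because $K_X$ has size $1/\e$ relative to $\xi_\e$. The additional ingredient is a sharp inequality (Proposition \ref{prop:convex}). It bounds the derivative of the energy in the direction $H$ by the energy along the fibres. Its proof needs no model metric near the singular fibres.

Section \ref{sec:pre} recalls the non-Archimedean formalism. The comparison principle is proved in Section \ref{sec:comp}, and the sharp inequality in Section \ref{sec:vert}. Section \ref{sec:conti} contains the proofs of Theorems \ref{thm:delta} and \ref{thm:sigma}. Section \ref{sec:exist} deduces the existence results, and Section \ref{sec:further} lists what remains open.

\section{Preliminaries}
\label{sec:pre}

In this section $Y$ is a projective manifold of dimension $n$ and $\xi$ is an ample $\QQ$-line bundle on $Y$. Our references are \cite{BJ22,BJ23}.

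\subsection{Non-Archimedean potentials}
Let $Y^\an$ be the compact space of semivaluations on $Y$. Let $Y^\dv$ be the subset of valuations $c\ord_F$, with $F$ a prime divisor over $Y$ and $c\in\QQ_{\geq0}$. A \emph{divisorial measure} is a probability measure with finite support in $Y^\dv$.

A \emph{test configuration} is a $\CC^*$-equivariant projective modification $\mathcal Y\to Y\times\PP^1$ which is an isomorphism away from $t=0$. Each $v\in Y^\dv$ has a $\CC^*$-invariant extension $\tilde v$ to $\CC(Y)(t)$ with $\tilde v(t)=1$, and $A_{Y\times\PP^1}(\tilde v)=A_Y(v)+1$. On a suitable smooth test configuration we have $\tilde v=b_G^{-1}\ord_G$, where $G$ is a component of the central fibre and $b_G$ is its multiplicity. We then write $v=v_G$.

A $\QQ$-Cartier divisor supported on the central fibre defines a continuous function $g$ on $Y^\an$. Its value at $v$ is obtained by applying $\tilde v$ to the divisor. We identify $g$ with the divisor, and classes $\theta\in N^1(Y)$ with their pullbacks to $\mathcal Y$. Then $n+1$ classes of the form $\Theta=\theta+g$ have an intersection number, and $n$ of them define a measure
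$$
\Theta_1\wedge\dots\wedge\Theta_n:=\sum_Gb_G\,(\Theta_1\cdots\Theta_n\cdot G)\,\delta_{v_G}.
$$
The integral of $g$ against this measure is $g\cdot\Theta_1\cdots\Theta_n$. If the $\Theta_i$ are nef on the central fibre, then the measure is positive and the Hodge index inequality $g^2\cdot\Theta_1\cdots\Theta_{n-1}\leq0$ holds.

A \emph{Fubini--Study potential} of $\xi$ is a function
\begin{equation}
\label{eq:FS}
\varphi(v)=r^{-1}\max_i\{\lambda_i-v(s_i)\},
\end{equation}
where the $s_i\in H^0(Y,r\xi)$ have no common zero and $\lambda_i\in\mathbb Z$. The class $\xi+\varphi$ is then semiample over $\PP^1$. A \emph{potential} is a uniform limit of Fubini--Study potentials. Intersection numbers and measures extend to potentials by continuity.

\subsection{Energy functionals}
Put $V=\xi^n$. For potentials $\varphi,\psi$, write $\Phi=\xi+\varphi$ and $\Psi=\xi+\psi$, and define
$$
\MA(\varphi):=\frac{\Phi^{\wedge n}}{V},\qquad E(\varphi):=\frac{\Phi^{n+1}}{(n+1)V},\qquad J(\varphi):=\sup\varphi-E(\varphi),
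$$
$$
I(\varphi,\psi):=\int(\varphi-\psi)\big(\MA(\psi)-\MA(\varphi)\big)=-\frac1V\sum_{j=0}^{n-1}(\varphi-\psi)^2\cdot\Phi^j\cdot\Psi^{n-1-j}.
$$
We add the class as a subscript when necessary. As in the K\"ahler case, we have
\begin{equation}
\label{eq:concave}
0\leq E(\varphi)-E(\psi)-\int(\varphi-\psi)\MA(\varphi)\leq I(\varphi,\psi),
\end{equation}
and Ding's inequality $J(t\varphi)\leq t^{1+1/n}J(\varphi)$ holds for $t\in[0,1]$. For $\Theta=\theta+g$ put
$$
\cJ^\Theta(\varphi):=\frac{\Theta\cdot\Phi^n}{V}-\frac{n\,\theta\cdot\xi^{n-1}}{V}E(\varphi).
$$
This is linear in $\Theta$, and $\cJ^\theta(\varphi)=\frac{d}{ds}\big|_{s=0}E_{\xi+s\theta}(\varphi)$. The energy of a probability measure $\mu$ is
$$
\|\mu\|_\xi:=\sup_\varphi\Big(E(\varphi)-\int\varphi\,d\mu\Big).
$$

\begin{theorem}[\cite{BJ22,BJ23}]
\label{thm:BJ}
There are constants $\alpha\in(0,1)$ and $C_n>0$, depending only on $n$, with the following properties.
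\begin{enumerate}
\item Every divisorial measure equals $\MA(\varphi)$ for some potential $\varphi$. The energy of the Dirac mass at $v\in Y^\dv$ is the expected vanishing order $S_\xi(v)$.
\item If $\mu=\MA(\varphi)$, then $\|\mu\|=E(\varphi)-\int\varphi\,d\mu$ and $n^{-1}J(\varphi)\leq\|\mu\|\leq nJ(\varphi)$. Moreover $\nabla_\theta\|\mu\|_\xi:=\frac{d}{ds}\big|_{s=0}\|\mu\|_{\xi+s\theta}$ exists and equals $\cJ^\theta(\varphi)$.
\item If $J(\varphi),J(\psi),\|\mu\|,\|\mu'\|\leq R$, then
$$\Big|\int(\varphi-\psi)\,d(\mu-\mu')\Big|\leq C_nI(\varphi,\psi)^\alpha R^{1-\alpha}.$$
\item If $a\xi\pm\theta$ are nef and $J(\varphi),J(\psi)\leq R$, then
$$|\cJ^\theta(\varphi)-\cJ^\theta(\psi)|\leq C_n\,a\,I(\varphi,\psi)^\alpha R^{1-\alpha}.$$
Also $\big|\nabla_\theta\|\mu\|\big|\leq C_n\,a\|\mu\|$.
\end{enumerate}
\end{theorem}

It is essential for us that these constants do not depend on $\xi$. The next lemma is the rescaling argument of \cite{Z}, in the form that we need.

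\begin{lemma}
\label{lem:scale}
If two probability measures satisfy $\mu\leq C\mu'$, then $\|\mu\|\leq C^{n+1}\|\mu'\|$.
\end{lemma}

\begin{proof}
Let $\sup\varphi=0$ and $t=C^{-n}\leq1$. By Ding's inequality,
$$
-\int\varphi\,d\mu\leq-\frac Ct\int t\varphi\,d\mu'\leq\frac Ct\big(\|\mu'\|+J(t\varphi)\big)\leq C^{n+1}\|\mu'\|+J(\varphi).
$$
Since $J(\varphi)=-E(\varphi)$, the lemma follows.
\end{proof}

\subsection{Stability thresholds}
For a divisorial measure $\mu$ put
$$
\Ent(\mu):=\int A_Y\,d\mu,\qquad\beta(\mu):=\Ent(\mu)+\nabla_{K_Y}\|\mu\|_\xi.
$$
Thus $\beta$ is the non-Archimedean K-energy. The two thresholds are
$$
\delta(\xi):=\inf_v\frac{A_Y(v)}{S_\xi(v)},\qquad\sigma(\xi):=\inf_\mu\frac{\beta(\mu)}{\|\mu\|_\xi},
$$
where the trivial valuation and its Dirac mass are excluded.

\begin{theorem}[\cite{Li,BJ23,BJ25}]
\label{thm:YTD}
If $\sigma(\xi)>0$, then $c_1(\xi)$ contains a cscK metric. If $c_1(\xi)$ contains a cscK metric, then $\sigma(\xi)\geq0$.
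\end{theorem}

By Trusiani's work \cite{T}, $\sigma(\xi)$ is also the usual threshold of uniform K-stability. We will not need this fact.

\section{The comparison principle}
\label{sec:comp}

In this section $f$ is an arbitrary fibration and $\chi$ is an arbitrary class on $B$. We write $\xi=\xi_\e$ and $V=\xi^n$, and we omit $f^*$ from the notation. Functionals without a subscript refer to $\xi$. Constants, including those in $O(\cdot)$, depend only on $f,L,H,\chi$.

Put $V_B=L^b$, $V_F=H^m\cdot X_y$ and
$$
\kappa:=\frac{f_*(H^{m+1})}{(m+1)V_F}\in N^1(B)_\QQ.
$$

\subsection{Potentials from the base}
A potential $u$ of $L$ on $B$ is also a potential of $\xi$ on $X$. Write $U=L+u$ and $\Psi=\xi+u=U+\e H$. For $0\leq k\leq b$ define
$$
\mu_k:=\frac{U^{\wedge k}\wedge H^{\wedge(n-k)}}{L^k\cdot H^{n-k}},\qquad t_k:=\binom nk\frac{\e^{n-k}\,L^k\cdot H^{n-k}}{V}.
$$
The $\mu_k$ are probability measures, and
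\begin{equation}
\label{eq:tk}
\MA(u)=\sum_{k=0}^bt_k\mu_k,\qquad\sum_{k=0}^b t_k=1,\qquad t_k=O(\e)\ \text{ for }k<b.
\end{equation}
The projection formula gives
\begin{equation}
\label{eq:push}
f_*\big(U^{\wedge k}\wedge L^{\wedge(b-k)}\wedge H^{\wedge m}\big)=V_F\,U^{\wedge k}\wedge L^{\wedge(b-k)}.
\end{equation}
In particular $f_*\mu_b=\MA_L(u)$.

\begin{lemma}
\label{lem:dom}
For $0\leq k\leq b$ we have
$$
U^{\wedge k}\wedge(L+H)^{\wedge(n-k)}\leq C\,U^{\wedge k}\wedge L^{\wedge(b-k)}\wedge H^{\wedge m}.
$$
\end{lemma}

\begin{proof}
We may assume that $u$ is Fubini--Study, defined on a test configuration $\cB$ of $B$. Both measures can be computed on the normalization of $X\times_B\cB$. Let $G$ be a component of its central fibre.

Since $U$ is semiample on the central fibre of $\cB$, the pushforward of $U^k\cdot G$ to $X$ is a nonnegative combination of subvarieties $Z$ with $\dim Z=n-k$ and $\dim f(Z)\leq b-k$. By flatness, such a $Z$ is a component of $f^{-1}(f(Z))$, and $\dim f(Z)=b-k$. Hence
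$$
(L+H)^{n-k}\cdot Z\leq f_*\big((L+H)^{n-k}\big)\cdot f(Z)\leq C\,L^{b-k}\cdot f(Z)\leq C'\,L^{b-k}\cdot H^m\cdot Z.
$$
The second inequality holds because a fixed cohomology class on $B$ has a smooth representative. The third holds because the $H$-degree of an $m$-dimensional subvariety is bounded below. This compares the masses of the two measures at $v_G$.
\end{proof}

\begin{lemma}
\label{lem:expand}
Let $\sup u=0$ and $j=J_L(u)$. Then $\|\mu_k\|_\xi=O(j)$ for all $k$, and
$$
E(u)=E_L(u)+O(\e j),\quad\cJ^\chi(u)=\cJ_L^\chi(u)+O(\e j),\quad\cJ^H(u)=\cJ^\kappa_L(u)+O(\e j).
$$
\end{lemma}

\begin{proof}
We first claim that any product of $n+1$ classes taken from $U,L,H,\chi$ is $O(j)$. Replace the factors $U$ by $L$ one at a time. The final product vanishes. Each step contributes the integral of $u$ against a signed measure dominated by $C\,U^{\wedge k}\wedge(L+H)^{\wedge(n-k)}$, which is zero if $k>b$. By Lemma \ref{lem:dom} and \eqref{eq:push}, this integral is at most
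$$
C\int|u|\,U^{\wedge k}\wedge L^{\wedge(b-k)}\leq C(b+1)V_B\,j
$$
in absolute value. This proves the claim.

Now expand the numerator and denominator of $E_{L+s\chi+\e H}(u)$, and divide both by $(n+1)\binom nbV_F\e^m$. With $U_s=U+s\chi$ and $L_s=L+s\chi$, the projection formula gives
$$
E_{L+s\chi+\e H}(u)=\frac{\frac1{b+1}U_s^{b+1}+\e\,\kappa\cdot U_s^b+\e^2P(s,\e)}{L_s^b+b\e\,\kappa\cdot L_s^{b-1}+\e^2Q(s,\e)}.
$$
Here $P$ and $Q$ are polynomials, and all coefficients in the numerator are $O(j)$. So the derivatives of this function of $(s,\e)$ up to order two are $O(j)$. At the origin it agrees to first order with $E_{L+s\chi+\e\kappa}(u)$. The three expansions follow.

Finally, since $V\leq C\e^m$, Lemma \ref{lem:dom} gives
$$
\mu_k\leq\frac CV\Big(\frac12U+\frac12L+\e H\Big)^{\wedge n}=C\MA(u/2).
$$
By Lemma \ref{lem:scale} and the first expansion, $\|\mu_k\|_\xi\leq CJ(u/2)=O(j)$.
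\end{proof}

\subsection{Oscillation along the fibres}
The next lemma is a relative Izumi inequality. Its proof combines the standard approximation by multiplier ideals with Roth's generalized Wronskians.

\begin{lemma}
\label{lem:izumi}
Let $\varphi$ be a potential of $\xi$. If $v\in X^\dv$ and $v'\in X^\an$ have the same image $w$ in $B^\an$, then
$$
\varphi(v')-\varphi(v)\leq C\e A_X(v).
$$
\end{lemma}

\begin{proof}
By \eqref{eq:FS}, it suffices to show that $v(\Gamma)\leq v'(\Gamma)+CA_X(v)$ for every effective $\QQ$-divisor $\Gamma\sim_\QQ H+\e^{-1}L$.

Let $\mathfrak b$ be the multiplier ideal of $\Gamma$. By definition $v(\mathfrak b)\geq v(\Gamma)-A_X(v)$, and by subadditivity $v'(\mathfrak b)\leq v'(\Gamma)$. By relative Nadel vanishing and Castelnuovo--Mumford regularity, there is a line bundle $M$, independent of $\Gamma$ and $\e$, such that $M\otimes\mathfrak b$ is $f$-generated (see \cite[Chapter 9]{La}). So we can choose a section $s$ of $M\otimes\mathfrak b$, over a neighbourhood of the centre of $w$, with $v'(s)=v'(\mathfrak b)$. It remains to show that $v(s)\leq v'(s)+CA_X(v)$.

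After twisting $M$ by a multiple of $L$, fix $\tau_1,\dots,\tau_N\in H^0(X,M)$ which form a basis of the sections of $M$ on the generic fibre. Write $s=\sum a_i\tau_i$ with $a_i\in\CC(B)$. Then $v'(s)\geq\min_iw(a_i)$.

Fix a transcendence basis of $\CC(X)$ over $\CC(B)$, and let $\partial_1,\dots,\partial_m$ be the corresponding derivations. Since the fibres are connected, their common field of constants is $\CC(B)$. So there are monomials $P_1,\dots,P_N$ in the $\partial_j$ such that the Wronskian matrix $\big(P_l(\tau_i/\tau_1)\big)$ is invertible. Hence
$$
a_i=\sum_lq_{il}\,P_l(s/\tau_1),
$$
where the $q_{il}\in\CC(X)$ do not depend on $s$.

A fixed nonzero rational function or section $q$ satisfies $|v(q)|\leq CA_X(v)$, because log canonical thresholds are positive. If a vector field $\partial$ is regular at the centre of $v$, then $v(\partial g)\geq v(g)-A_X(v)$ for all $g\in\CC(X)$. Indeed, for $v=\ord_F$ the lift of $\partial$ has a pole of order at most $A_X(v)-1$ along $F$. Using a finite affine cover of $X$, we get $v(\partial_jg)\geq v(g)-CA_X(v)$. Therefore $w(a_i)=v(a_i)\geq v(s)-CA_X(v)$ for all $i$, as required.
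\end{proof}

\subsection{Comparison of the energies}
The restriction of a divisorial valuation to $\CC(B)$ is divisorial or trivial, so $f_*$ preserves divisorial measures. We fix the following notation. Let $\mu$ be a divisorial measure on $X$, and put
\begin{equation}
\label{eq:setup}
\nu:=f_*\mu,\qquad h:=\Ent(\mu),\qquad\MA(\varphi)=\mu,\qquad\MA_L(u)=\nu,
\end{equation}
where the potentials are normalized by $\sup\varphi=\sup u=0$.

\begin{proposition}
\label{prop:comparison}
In the situation of \eqref{eq:setup}, the following hold.
\begin{enumerate}
\item $\|\nu\|_L=O(h)$, $J_L(u)=O(h)$ and $I(\varphi,u)=O(\e h)$.
\item $\int(\varphi-u)\,d(\mu_k-\mu)=O(\e^\alpha h)$ for $0\leq k\leq b$.
\item $\|\mu\|_\xi=\|\nu\|_L+O(\e h)$.
\item $\nabla_\chi\|\mu\|_\xi=\nabla_\chi\|\nu\|_L+O(\e^\alpha h)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Both $\varphi$ and $u$ are potentials of the fixed class $L+H$, whose $\alpha$-invariant is positive. So $|\varphi|,|u|\leq CA_X$ on $X^\dv$. It follows that $\|\mu\|_\xi$ and $\|\nu\|_L$ are $O(h)$. By Theorem \ref{thm:BJ}.(2) and Lemma \ref{lem:expand}, so are $J(\varphi)$, $J_L(u)$, $J(u)$ and $\|\mu_k\|_\xi$.

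By \eqref{eq:tk},
\begin{equation}
\label{eq:I}
I(\varphi,u)=\sum_{k=0}^bt_k\int(\varphi-u)\,d(\mu_k-\mu).
\end{equation}
Each integral here is $O(h)$. For example, $\int|\varphi|\,d\mu_k\leq\|\mu_k\|_\xi+J(\varphi)$. So the terms with $k<b$ contribute $O(\e h)$. For $k=b$, both $\mu_b$ and $\mu$ push forward to the finitely supported measure $\nu$. Thus $u$ drops out, and Lemma \ref{lem:izumi} bounds the term from above by $C\e h$. This proves (1).

Part (2) now follows from Theorem \ref{thm:BJ}.(3). For (3), use \eqref{eq:concave} and Lemma \ref{lem:expand}:
$$
\|\mu\|_\xi=E(u)-\int u\,d\nu+O\big(I(\varphi,u)\big)=E_L(u)-\int u\,d\nu+O(\e h).
$$
For (4), note that $a\xi\pm\chi$ are nef for some $a$ independent of $\e$. So Theorem \ref{thm:BJ}.(4) gives $\cJ^\chi(\varphi)=\cJ^\chi(u)+O(\e^\alpha h)$, and Lemma \ref{lem:expand} completes the proof.
\end{proof}

\section{Energy along the fibres}
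\label{sec:vert}

Proposition \ref{prop:comparison}.(4) does not apply to the direction $H$, which is what we need in case (F). For potentials $\varphi$ of $\xi$ and $u$ of $L$, define the \emph{fibre energy}
$$
\cE_u(\varphi):=\frac{(\Phi^{m+1}-\Psi^{m+1})\cdot U^b}{(m+1)\e^mV_FV_B}.
$$
Also put $\bar k:=\sum_kkt_k=n\,L\cdot\xi^{n-1}/V$.

\subsection{A convexity inequality}
The following holds for any fibration. It rests on the convexity of twisted energy functionals along geodesics, which goes back to Chen \cite{C00a}.

\begin{proposition}
\label{prop:convex}
For $k<b$ put $c_k:=(t_b^{-1}+b-k)t_k$, so that $0<c_k=O(\e)$. Write $\Delta:=E(\varphi)-E(u)$. Then
$$
\cE_u(\varphi)+\cJ^U(\varphi)-\cJ^U(u)-\Delta\geq-\sum_{k<b}c_k\Big(\int(\varphi-u)\,d\mu_k-\Delta\Big).
$$
\end{proposition}

\begin{proof}
We first prove the analogous inequality for smooth forms. Let $\omega\in c_1(H)$ be K\"ahler, and let $\theta$ be the pullback of a semipositive form in $c_1(L)$. Put $\Omega=\theta+\e\omega$. Let $\phi$ be smooth with $\Omega_\phi:=\Omega+dd^c\phi\geq0$. For a closed $(p,p)$-form $T$ put
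$$
E^T(\phi):=\sum_{j=0}^{n-p}\int_X\phi\,T\wedge\Omega_\phi^j\wedge\Omega^{n-p-j}.
$$
In this part of the proof $E$ denotes $E^1/((n+1)V)$, and $\mu_k$ denotes the probability measure proportional to $\theta^k\wedge\omega^{n-k}$. The analogue of the left hand side is
$$
G(\phi):=\frac{E^{\theta^b}(\phi)}{(m+1)\e^mV_FV_B}+\frac{E^\theta(\phi)}V-(\bar k+1)E(\phi).
$$

By approximation we may assume that $\Omega_\phi>0$. Let $\phi_t$ be the $C^{1,1}$ geodesic from $0$ to $\phi$ \cite{C00b,CTW}. Then $E(\phi_t)$ is affine in $t$. For $T=\theta$ or $T=\theta^b$, the function $E^T(\phi_t)$ is convex, since its $dd^c$ in the complexified time variable is the fibre integral of a positive current. Its derivative at $t=0$ is $(n-p+1)\int\dot\phi_0\,T\wedge\Omega^{n-p}$.

Since $\theta^{b+1}=0$, we have
$$
\frac{\theta^b\wedge\Omega^m}{\e^mV_FV_B}=\mu_b,\qquad\frac{n\,\theta\wedge\Omega^{n-1}}V=\sum_kkt_k\mu_k,\qquad\frac{\Omega^n}V=\sum_kt_k\mu_k.
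$$
So convexity gives $G(\phi)\geq\int\dot\phi_0\,d\rho$, where
$$
\rho=\mu_b+\sum_{k=0}^b(k-\bar k-1)t_k\mu_k=K\,\frac{\Omega^n}V-\sum_{k<b}c_k\mu_k
$$
and $K=t_b^{-1}+b-\bar k-1=\sum_{k<b}c_k$. Now $\int\dot\phi_0\,\Omega^n/V=E(\phi)$. Also $\dot\phi_0\leq\phi$, because $\phi_t$ is convex in $t$. Hence
\begin{equation}
\label{eq:arch}
G(\phi)+\sum_{k<b}c_k\Big(\int\phi\,d\mu_k-E(\phi)\Big)\geq0.
\end{equation}

The left hand side of \eqref{eq:arch} has the form $\int_X\phi\,R(\Omega_\phi,\theta,\omega)$. Here $R$ is a homogeneous polynomial of degree $n$ whose coefficients depend only on the classes. The proposition asserts precisely that $(\varphi-u)\cdot R(\Phi,U,H)\geq0$.

By continuity we may assume that $\varphi$ and $u$ are Fubini--Study. To the data \eqref{eq:FS} attach the smooth semipositive metrics with weights $r^{-1}\log\sum_ie^{s\lambda_i}|s_i|^2$, for $s\geq0$. This gives metrics $\varphi^s$ on $\xi$ and $u^s$ on $L$. Let $\eta$ be a metric on $H$ with curvature $\omega$. Apply \eqref{eq:arch} with $\theta=dd^cu^s$ and $\phi=\varphi^s-u^s-\e\eta$. The left hand side is a fixed linear combination of Deligne pairings of these metrics. By \cite[Theorem 4.2]{BHJ}, the slope of such a pairing as $s\to\infty$ is the corresponding intersection number on a common test configuration. So dividing by $s$ and letting $s\to\infty$ gives the assertion.
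\end{proof}

\subsection{Delta invariants of the fibres}
From now until the end of this section we assume (F). Each fibre has $\delta(X_y)>1$ by \cite{LXZ}, and $y\mapsto\delta(X_y)$ is lower semicontinuous in the Zariski topology by \cite{BL}. Hence
$$
\delta_{\min}:=\inf_y\delta(X_y)>1.
$$
We will combine basis type divisors with inversion of adjunction, as is done in \cite{CP,BLXZ}.

\begin{proposition}
\label{prop:fibre}
Let $\mu$ be a divisorial measure on $X$, let $\nu=f_*\mu$, and let $\MA_L(u)=\nu$. Then every potential $\varphi$ of $\xi$ satisfies
$$
\cE_u(\varphi)-\int(\varphi-u)\,d\mu\leq\frac\e{\delta_{\min}}\Big(\int A_X\,d\mu-\int A_B\,d\nu\Big).
$$
\end{proposition}

\begin{proof}
We may assume that $\varphi$ is Fubini--Study and that $\varphi\leq0$. By flattening, $\varphi$ is defined on a test configuration $\cX'$ (possibly not normal) with a flat morphism $F'$ to a smooth test configuration $\cB$ of $B$. Put
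$$
e_\varphi:=\frac1{(m+1)\e^mV_F}F'_*\Big(\sum_{j=0}^m\varphi\cdot\Phi^j\cdot\xi^{m-j}\Big).
$$
This is a $\QQ$-divisor supported on the central fibre of $\cB$. By flatness it commutes with pullback to higher test configurations. We regard it as a continuous function on $B^\an$. The projection formula gives $\cE_u(\varphi)=\int(e_\varphi-u)\MA_L(u)$, first for Fubini--Study $u$ and then for all $u$ by continuity. So it suffices to prove that
\begin{equation}
\label{eq:pointwise}
e_\varphi(w)-\varphi(v)\leq\frac\e{\delta_{\min}}\big(A_X(v)-A_B(w)\big)
\end{equation}
for every $v\in X^\dv$ with image $w$.

We can arrange that $\tilde w=b_W^{-1}\ord_W$ for a component $W$ of the central fibre of $\cB$. Let $\cO=\cO_{\cB,W}$, with uniformizer $\varpi$. Let $F:\cX:=X\times_B\cB\to\cB$ be the projection. Then $\cX$ is normal, and $K_{\cX/\cB}$ is the pullback of $K_{X/B}$. The centre of $\tilde v$ on $\cX$ dominates $W$. Since $A_{B\times\PP^1}(\tilde w)=A_B(w)+1$, we get
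\begin{equation}
\label{eq:logdisc}
A_{(\cX,F^*W)}(\tilde v)=A_X(v)-A_B(w).
\end{equation}

For large and divisible $k$, consider the free $\cO$-modules
$$
\Lambda'_k:=H^0(\cX'_\cO,k\Phi)\subseteq\Lambda_k:=H^0(\cX_\cO,k\xi),
$$
and let $N_k$ be their common rank. Choose a basis $\tau_i$ of $\Lambda_k$ and integers $a_i\geq0$ such that the $\varpi^{a_i}\tau_i$ form a basis of $\Lambda'_k$. The asymptotic Riemann--Roch formula over $\cO$ (see \cite[Theorem A]{BE}) says that
$$
\lim_{k\to\infty}\frac1{kN_k}\sum_ia_i=-b_W\,e_\varphi(w).
$$
Every element $s$ of $\Lambda'_k$ satisfies $\tilde v(s)\geq-k\varphi(v)$. Thus $\tilde v(\tau_i)\geq-k\varphi(v)-a_i/b_W$. So the divisor $\Gamma_k:=(kN_k)^{-1}\sum_i\operatorname{div}(\tau_i)$ satisfies
\begin{equation}
\label{eq:basis}
\liminf_{k\to\infty}\tilde v(\Gamma_k)\geq e_\varphi(w)-\varphi(v).
\end{equation}

Let $p\in W$ be a very general point, and let $y\in B$ be its image. For every $k$, the $\tau_i$ restrict to a basis of $H^0(X_y,k\xi)$ on the fibre $F^{-1}(p)=X_y$. So $(X_y,d_k\Gamma_k|_{X_y})$ is log canonical, where $d_k$ is the infimum of the log canonical thresholds of $k$-basis type divisors of $\xi|_{X_y}$. By \cite[Theorem A]{BlJ}, $d_k\to\delta(X_y)/\e\geq\delta_{\min}/\e$.

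Apply inversion of adjunction \cite{K} successively to a system of local coordinates at $p$, one of which is an equation of $W$. It shows that $(\cX,F^*W+d_k\Gamma_k)$ is log canonical near $F^{-1}(p)$. The centre of $\tilde v$ meets this fibre. So \eqref{eq:logdisc} gives $d_k\,\tilde v(\Gamma_k)\leq A_X(v)-A_B(w)$. Together with \eqref{eq:basis}, this proves \eqref{eq:pointwise}.
\end{proof}

Let $w=c\ord_W$, where $W$ is a prime divisor on a smooth birational model $B'$ of $B$. The fibres of $f$ are integral, so the pullback of $W$ to $X\times_BB'$ is a prime divisor over the generic point of $W$. Let $w^\sharp$ be $c$ times its order of vanishing. Then $A_X(w^\sharp)=A_B(w)$, since the relative canonical class commutes with base change. On the other hand, \eqref{eq:pointwise} with $\varphi=0$ gives $A_X(v)\geq A_B(w)$ for all $v$ over $w$. So $A_f=A_B$, as claimed in the introduction.

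Over the generic point of $W$, any section $s$ is divisible by the corresponding power of an equation of $W$. Hence $v'(s)\geq w^\sharp(s)$ for every $v'\in X^\an$ over $w$, and so
\begin{equation}
\label{eq:max}
\varphi(v')\leq\varphi(w^\sharp)\quad\text{for every potential }\varphi\text{ of }\xi.
\end{equation}
For a divisorial measure $\nu$ on $B$, let $\nu^\sharp$ be its image under $w\mapsto w^\sharp$.

\subsection{The derivative in the direction $H$}

\begin{proposition}
\label{prop:H}
In the situation of \eqref{eq:setup}, we have
$$
\nabla_H\|\mu\|_\xi\leq\nabla_\kappa\|\nu\|_L+\frac1{\delta_{\min}}\Big(h-\int A_B\,d\nu\Big)+C\e^\alpha h.
$$
If $\mu=\nu^\sharp$, then $\nabla_H\|\mu\|_\xi=\nabla_\kappa\|\nu\|_L+O(\e^\alpha h)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:expand}, $\cJ^H(u)=\nabla_\kappa\|\nu\|_L+O(\e h)$. So we have to estimate $\cJ^H(\varphi)-\cJ^H(u)$. Put $g=\varphi-u$ and $\Delta=E(\varphi)-E(u)$.

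Since $\Psi=\Phi-g$, the definition of $\cJ$ gives $\cJ^\Psi(\varphi)=E(\varphi)-\int g\,d\mu$ and $\cJ^\Psi(u)=E(u)$. As $\e H=\Psi-U$, Proposition \ref{prop:convex} yields
\begin{align*}
\e\big(\cJ^H(\varphi)-\cJ^H(u)\big)&=\Delta-\int g\,d\mu-\big(\cJ^U(\varphi)-\cJ^U(u)\big)\\
&\leq\cE_u(\varphi)-\int g\,d\mu+\sum_{k<b}c_k\Big(\int g\,d\mu_k-\Delta\Big).
\end{align*}
By \eqref{eq:concave} we have $\Delta\geq\int g\,d\mu$. So Proposition \ref{prop:comparison}.(2) bounds the last sum from above by $C\e^{1+\alpha}h$. The first assertion now follows from Proposition \ref{prop:fibre}.

Next assume that $\mu=\nu^\sharp$. By \eqref{eq:max}, the term $k=b$ in \eqref{eq:I} is nonpositive. So Proposition \ref{prop:comparison}.(2) gives the improved bound $I(\varphi,u)=O(\e^{1+\alpha}h)$. We use the identity
$$
\Phi^n-\Psi^n=n\,g\cdot\Psi^{n-1}+\sum_{j=0}^{n-2}(n-1-j)\,g^2\cdot\Phi^j\cdot\Psi^{n-2-j}.
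$$
Since $\Psi=U+\e H$, the Hodge index inequality shows that
$$
0\leq-g^2\cdot\e H\cdot\Phi^j\cdot\Psi^{n-2-j}\leq-g^2\cdot\Phi^j\cdot\Psi^{n-1-j}\leq V\,I(\varphi,u).
$$
Moreover, $\Delta=\int g\MA(u)+O(I(\varphi,u))$ by \eqref{eq:concave}. The measure $nV^{-1}\e H\wedge\Psi^{\wedge(n-1)}$ equals $\sum_k(n-k)t_k\mu_k$, and it has mass $n-\bar k$. Therefore
$$
\e\big(\cJ^H(\varphi)-\cJ^H(u)\big)=\sum_{k=0}^b(\bar k-k)t_k\int g\,d\mu_k+O\big(I(\varphi,u)\big).
$$
The coefficients $(\bar k-k)t_k$ are all $O(\e)$, and their sum is zero. So we may replace $\mu_k$ by $\mu_k-\mu$. By Proposition \ref{prop:comparison}.(2), the right hand side is $O(\e^{1+\alpha}h)$.
\end{proof}

\section{Continuity at the boundary}
\label{sec:conti}

\subsection{Proof of Theorem \ref{thm:delta}}
Let $v\in X^\dv$ have image $w$. Apply Proposition \ref{prop:comparison} to the Dirac mass at $v$. It gives
$$
S_L(w)\leq CA_X(v),\qquad|S_{\xi_\e}(v)-S_L(w)|\leq C\e A_X(v).
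$$
By the definition of $A_f$, we have $\delta_f(L)^{-1}=\sup_vS_L(w)/A_X(v)$. This number is positive, and it is finite by the first inequality. The second inequality gives $|\delta(\xi_\e)^{-1}-\delta_f(L)^{-1}|\leq C\e$. \qed

\subsection{Proof of Theorem \ref{thm:sigma}}
For a divisorial measure $\nu$ on $B$, put
$$
h_f:=\int A_f\,d\nu,\qquad\beta_f(\nu):=h_f+\nabla_\chi\|\nu\|_L.
$$
Write $\sigma_f=\sigma_f(L)$. This number is finite by Theorem \ref{thm:BJ}.(4). If $f_*\mu=\nu$, then $h=\Ent(\mu)\geq h_f$.

In case (F), the class $H+K_{X/B}\equiv D-K_B$ comes from $B$. Expanding $f_*(H^{m+1})$ then gives $\kappa=-\CM+D-K_B$, that is, $\chi=D-\kappa$. Also
$$
\beta(\mu)=h-\nabla_H\|\mu\|_\xi+\nabla_D\|\mu\|_\xi.
$$
In case (CY) we simply have $\beta(\mu)=h+\nabla_\chi\|\mu\|_\xi$. Put $c=1-\delta_{\min}^{-1}>0$ in case (F), and $c=1$ in case (CY). Propositions \ref{prop:comparison} and \ref{prop:H} show that in both cases
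\begin{equation}
\label{eq:lower}
\beta(\mu)\geq\beta_f(\nu)+c\,(h-h_f)-C\e^\alpha h.
\end{equation}

We first prove the lower bound. Put $r:=\beta_f(\nu)-\sigma_f\|\nu\|_L\geq0$. By Theorem \ref{thm:BJ}.(4) and Proposition \ref{prop:comparison}.(3),
$$
h_f\leq r+C\|\nu\|_L\leq r+C\|\mu\|_\xi+C\e h.
$$
So for small $\e$ we have $h\leq C\big(r+(h-h_f)+\|\mu\|_\xi\big)$. Now \eqref{eq:lower} and Proposition \ref{prop:comparison}.(3) give
\begin{align*}
\beta(\mu)-\sigma_f\|\mu\|_\xi&\geq r+c\,(h-h_f)-C\e^\alpha h\\
&\geq(1-C\e^\alpha)\,r+(c-C\e^\alpha)(h-h_f)-C\e^\alpha\|\mu\|_\xi.
\end{align*}
Once $\e$ is small, the first two terms are nonnegative for every $\mu$. Hence $\sigma(\xi_\e)\geq\sigma_f-C\e^\alpha$.

For the upper bound, choose a nontrivial $\nu$ with $\beta_f(\nu)\leq(\sigma_f+\e)\|\nu\|_L$. Then $h_f\leq C\|\nu\|_L$. In case (F) take $\mu=\nu^\sharp$, so that $h=h_f$. In case (CY) lift the atoms of $\nu$ to get $\mu$ with $h\leq h_f+\e\|\nu\|_L$. In both cases $h\leq C\|\nu\|_L$. So Propositions \ref{prop:comparison} and \ref{prop:H} give
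$$
\beta(\mu)\leq(\sigma_f+C\e^\alpha)\|\nu\|_L,\qquad\|\mu\|_\xi=(1+O(\e))\|\nu\|_L.
$$
Hence $\sigma(\xi_\e)\leq\sigma_f+C\e^\alpha$. \qed

\section{Existence of cscK metrics}
\label{sec:exist}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:sigma}, if $\sigma_f(L)\neq0$ then $\sigma(\xi_\e)$ has the same sign for all small $\e$. Both assertions now follow from Theorem \ref{thm:YTD}.
\end{proof}

The threshold is easy to compute when $\chi\equiv aL$ for some $a\in\QQ$. Since $\|\nu\|_{sL}=s\|\nu\|_L$, we then have $\nabla_\chi\|\nu\|_L=a\|\nu\|_L$. Moreover $\|\nu\|_L\leq\int S_L\,d\nu$ by convexity, with equality for Dirac masses. So
\begin{equation}
\label{eq:prop}
\sigma_f(L)=\delta_f(L)+a.
\end{equation}
In particular, Theorem \ref{thm:main} recovers Theorem \ref{thm:hattori}.(2).

\begin{proof}[Proof of Corollary \ref{cor:curve}]
Let $g$ be the genus of $B$. Since $A_f=A_B$, we have $\delta_f(L)=2/\deg L$. So \eqref{eq:prop} gives
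$$
\sigma_f(L)=\frac{2g+\deg\CM}{\deg L}.
$$
By \cite{CP}, $\deg\CM\geq0$, and the inequality is strict unless $f$ is isotrivial. Hence $\sigma_f(L)>0$.
\end{proof}

\begin{corollary}
Let $m\in\{2,3,4\}$, and let $f:X\to\PP^1$ be the blowup of $\PP^{m+1}$ along the base locus of a Lefschetz pencil of cubics. Then $f^*\cO(1)-\e K_X$ contains a cscK metric for all small $\e$.
\end{corollary}

\begin{proof}
The manifold $X$ is a divisor of bidegree $(3,1)$ in $\PP^{m+1}\times\PP^1$, so $-K_X$ is ample. Its fibres are cubics with at most one ordinary double point. These are K-stable by \cite{OSS,LX,Liu}. Finally $(-K_{X/\PP^1})^{m+1}=-2(m+2)(m-1)^m$, so $\deg\CM>0$.
\end{proof}

Our next examples have a base of any dimension.

\begin{corollary}
Let $f:X\to\PP^b$ be the Weierstrass fibration $y^2=x^3+g_2x+g_3$, where $g_2$ and $g_3$ are general forms of degrees $4e$ and $6e$. If $10e>b+1$, then for every ample $H$ the class $f^*\cO(1)+\e H$ contains a cscK metric for all small $\e$.
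\end{corollary}

\begin{proof}
Here $X$ is smooth, $f$ is flat, and $K_X=f^*\cO(e-b-1)$. Kodaira's canonical bundle formula, applied on birational models of $\PP^b$, gives
$$
A_f(w)=A_{\PP^b}(w)-\min\Big\{\frac{w(g_2)}4,\frac{w(g_3)}6\Big\}.
$$
The minimum is at most $(w(g_2)+w(g_3))/10$. This is at most $A_{\PP^b}(w)/10$, since $\{g_2g_3=0\}$ has simple normal crossings. As $\delta(\PP^b,\cO(1))=b+1$, formula \eqref{eq:prop} gives
$$
\sigma_f(\cO(1))\geq\frac9{10}(b+1)+e-b-1>0.\qedhere
$$
\end{proof}

When $e\leq b$, these manifolds are uniruled, so they are not covered by \cite{JSS}.

\section{Further discussions}
\label{sec:further}

\subsection{Unstable singular fibres}
In case (F) we have assumed that all fibres are K-stable. The assumption gives the constant $c>0$ in \eqref{eq:lower}, which absorbs the error terms, and it gives the lift $\nu^\sharp$. Proposition \ref{prop:convex} does not use it.

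\begin{question}
Does Theorem \ref{thm:sigma} hold when only the general fibre is K-stable, after $A_f$ is corrected by a term supported over the other fibres?
\end{question}

\subsection{Other fibrations}
We have not treated morphisms that fail to be flat, for which the proof of Lemma \ref{lem:dom} breaks down. Nor have we treated Fano fibres with a polarization other than the anticanonical one.

\begin{question}
Does Theorem \ref{thm:sigma} hold for every fibration whose fibres $(X_y,H|_{X_y})$ are uniformly K-stable?
\end{question}

Finally, Theorem \ref{thm:main} says nothing when $\sigma_f(L)=0$. That case is not determined by the limit of the thresholds.

\begin{thebibliography}{99}
\small
\bibitem{BlJ} H. Blum, M. Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. 365 (2020).
\bibitem{BL} H. Blum, Y. Liu, \emph{Openness of uniform K-stability in families of $\QQ$-Fano varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
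\bibitem{BLXZ} H. Blum, Y. Liu, C. Xu, Z. Zhuang, \emph{Relative stability theory and properness of K-moduli spaces}, preprint (2025).
\bibitem{BE} S. Boucksom, D. Eriksson, \emph{Spaces of norms, determinant of cohomology and Fekete points in non-Archimedean geometry}, Adv. Math. 378 (2021).
\bibitem{BHJ} S. Boucksom, T. Hisamoto, M. Jonsson, \emph{Uniform K-stability and asymptotics of energy functionals in K\"ahler geometry}, J. Eur. Math. Soc. 21 (2019).
\bibitem{BJ22} S. Boucksom, M. Jonsson, \emph{Global pluripotential theory over a trivially valued field}, Ann. Fac. Sci. Toulouse Math. 31 (2022).
\bibitem{BJ23} S. Boucksom, M. Jonsson, \emph{A non-Archimedean approach to K-stability, II: divisorial stability and openness}, J. Reine Angew. Math. 805 (2023).
\bibitem{BJ25} S. Boucksom, M. Jonsson, \emph{On the Yau--Tian--Donaldson conjecture}, preprint (2025).
\bibitem{C00a} X. X. Chen, \emph{On the lower bound of the Mabuchi energy and its application}, Int. Math. Res. Not. (2000).
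\bibitem{C00b} X. X. Chen, \emph{The space of K\"ahler metrics}, J. Differential Geom. 56 (2000).
\bibitem{CTW} J. Chu, V. Tosatti, B. Weinkove, \emph{On the $C^{1,1}$ regularity of geodesics in the space of K\"ahler metrics}, Ann. PDE 3 (2017).
\bibitem{CP} G. Codogni, Z. Patakfalvi, \emph{Positivity of the CM line bundle for families of K-stable klt Fano varieties}, Invent. Math. 223 (2021).
\bibitem{DR} R. Dervan, J. Ross, \emph{Stable maps in higher dimensions}, Math. Ann. 374 (2019).
\bibitem{DS} R. Dervan, L. M. Sektnan, \emph{Extremal metrics on fibrations}, Proc. Lond. Math. Soc. 120 (2020).
\bibitem{F04} J. Fine, \emph{Constant scalar curvature K\"ahler metrics on fibred complex surfaces}, J. Differential Geom. 68 (2004).
\bibitem{F07} J. Fine, \emph{Fibrations with constant scalar curvature K\"ahler metrics and the CM-line bundle}, Math. Res. Lett. 14 (2007).
\bibitem{H} M. Hattori, \emph{On K-stability of Calabi--Yau fibrations}, preprint (2022).
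\bibitem{JSS} W. Jian, Y. Shi, J. Song, \emph{A remark on constant scalar curvature K\"ahler metrics on minimal models}, Proc. Amer. Math. Soc. 147 (2019).
\bibitem{K} M. Kawakita, \emph{Inversion of adjunction on log canonicity}, Invent. Math. 167 (2007).
\bibitem{La} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry II}, Springer (2004).
\bibitem{Li} C. Li, \emph{Geodesic rays and stability in the cscK problem}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\bibitem{Liu} Y. Liu, \emph{K-stability of cubic fourfolds}, J. Reine Angew. Math. 786 (2022).
\bibitem{LX} Y. Liu, C. Xu, \emph{K-stability of cubic threefolds}, Duke Math. J. 168 (2019).
\bibitem{LXZ} Y. Liu, C. Xu, Z. Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. 196 (2022).
\bibitem{OSS} Y. Odaka, C. Spotti, S. Sun, \emph{Compact moduli spaces of del Pezzo surfaces and K\"ahler--Einstein metrics}, J. Differential Geom. 102 (2016).
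\bibitem{SD} Z. Sj\"ostr\"om Dyrefelt, \emph{CscK metrics on birational models of projective varieties}, arXiv:2608.03572.
\bibitem{T} A. Trusiani, \emph{A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations}, preprint (2026).
\bibitem{Z} K. Zhang, \emph{Continuity of delta invariants and twisted K\"ahler--Einstein metrics}, Adv. Math. 388 (2021).
\end{thebibliography}

\end{document}
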